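\documentclass[a4paper,USenglish,cleveref,numberwithinsect]{lipics-v2021}
\usepackage{mathtools,booktabs}
\hideLIPIcs
\nolinenumbers
\numberwithin{equation}{section}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\lcs}{\operatorname{\mathsf{lcs}}}
\newcommand{\ed}{\operatorname{\mathsf{ed}}}
\newcommand{\lo}{\operatorname{\mathsf{lo}}}
\newcommand{\hi}{\operatorname{\mathsf{hi}}}

\title{Edit Distance and Longest Common Subsequence in Depth $o(\log^2 n)$}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
We show that the edit distance and the length of a longest common subsequence of two words of length $n$ can be computed exactly by uniform Boolean circuits of fan-in two, polynomial size and depth $\Oh(\log^{7/4} n\log\log n)$. This improves on the depth $\Oh(\log^2 n)$ that follows from general shortest-path algorithms. The same bound holds for the min-plus product of $n$ Monge matrices, and hence for distances and reachability in layered grid graphs. The proof reduces these problems to networks of monotone maps.
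\end{abstract}

\section{Introduction}

A word is a \emph{subsequence} of a word $v$ if it arises from $v$ by deleting letters. The length of a longest common subsequence of $u$ and $v$ is denoted by $\lcs(u,v)$. The \emph{edit distance} $\ed(u,v)$ is the least number of insertions, deletions and substitutions that turn $u$ into $v$. Both numbers can be read off from distances in a weighted grid graph~\cite{WF74}. This paper is about their parallel complexity, measured as the depth of Boolean circuits of fan-in two.

Distances in any graph with small weights can be computed by $\log n$ min-plus squarings of depth $\Oh(\log n)$ each. Hence both problems have depth $\Oh(\log^2 n)$. Aggarwal and Park~\cite{AP88} and Apostolico et al.~\cite{AALM90} used the Monge property of distances in a grid to obtain work-efficient parallel algorithms. These algorithms still perform logarithmically many matrix products one after another. To our knowledge, no bound of the form $o(\log^2 n)$ on the circuit depth has been published.

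As for lower bounds, Lohrey~\cite{Loh26} recently proved that it is $\NC^1$-hard to decide whether $u$ is a subsequence of $v$, that is, whether $\lcs(u,v)=|u|$. This special case belongs to deterministic logspace ($\LL$), and he asked for its precise complexity. The general problems belong to $\NL$. If they were hard for $\LL$ or $\NL$, then $\log^2 n$ would presumably be the right depth. We prove that it is not the right depth.

\begin{theorem}\label{thm:main}
For words $u,v$ of length at most $n$, the numbers $\ed(u,v)$ and $\lcs(u,v)$ can be computed by logspace-uniform circuits of fan-in two, polynomial size and depth $\Oh(\log^{7/4}n\log\log n)$.
\end{theorem}

The only property of words that we use is the Monge property, which is recalled in \Cref{sec:monge}.

\begin{theorem}\label{thm:monge}
Let $c$ be a constant. The min-plus product of at most $n$ Monge matrices of dimension $n\times n$ with integer entries in $[-n^c,n^c]$ can be computed by logspace-uniform circuits of fan-in two, polynomial size and depth $\Oh(\log^{7/4}n\log\log n)$.
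\end{theorem}

\Cref{thm:monge} also covers weighted edit distance and dynamic time warping with polynomially bounded costs, the discrete Fr\'echet distance, and reachability in layered grid graphs; see \Cref{sec:words}. All these problems therefore have formulas of size $2^{\log^{7/4+o(1)}n}$, as opposed to $n^{\Oh(\log n)}$. By Borodin's simulation~\cite{Bor77} they can be solved in deterministic space $\log^{7/4+o(1)}n$. Moreover, none of them is hard for $\LL$ under $\NC^1$ many-one reductions, unless all of $\LL$ has circuits of depth $\log^{7/4+o(1)}n$. For the subsequence problem this is evidence against $\LL$-completeness. We do not determine whether it belongs to $\NC^1$, and we do not claim that the exponent $7/4$ is optimal.

Lohrey's $\mathsf{PSPACE}$-hardness proof for compressed words~\cite{Loh26} encodes a sequence of monotone maps by an instance of the subsequence problem. We go in the opposite direction and translate Monge products into networks of monotone maps. Our main tool says that the exact behavior of such a network can be computed with little branching, once a rounded version has been solved. The rounded versions are supplied by a pipeline in which length and precision grow simultaneously.

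\subparagraph{Further related work.}
Pipelining over successively finer approximations goes back to Cole's merge sort~\cite{Col88}. Reweighting by approximate distances is the usual scaling method for shortest paths~\cite{Gab85}, and halving a path at its middle is Savitch's technique~\cite{Sav70}. Allender et al.~\cite{ABCDR09} studied reachability in grid graphs, including the layered case. Abboud et al.~\cite{AHVW16} simulated branching programs by edit distance, with a superpolynomial blow-up for programs of polynomial width. For polynomial-time algorithms in sublinear space see Kiyomi, Horiyama and Otachi~\cite{KHO21}, and for catalytic space see Chmel et al.~\cite{CDKMR26}.

\section{Preliminaries}

All logarithms are binary, and $[a,b]$ is the set of integers $z$ with $a\le z\le b$. Throughout the paper, $n$ is the size parameter of \Cref{thm:monge} and
\[
 \lambda=\lceil(\log n)^{1/4}\rceil,\qquad K=2^{\lambda^3}.
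\]
Thus $n\le K^\lambda\le n^{\Oh(1)}$. The letter $c$ stands for an arbitrary constant, on which the $\Oh$-notation may depend. All tables have size $n^{\Oh(1)}$, and all integers have $\Oh(\log n)$ bits.

\subsection{Complexity}

A \emph{round} is a circuit of fan-in two, size $n^{\Oh(1)}$ and depth $\Oh(\log n\log\log n)$. Polynomially many independent rounds can be run in parallel as one round. We must show that $\Oh(\lambda^3)$ rounds suffice for \Cref{thm:monge}.

The following operations have depth $\Oh(\log n)$ and polynomial size~\cite{Vol99}: table lookups, arithmetic on $\Oh(\log n)$-bit numbers, and minima, maxima, sums and counts over polynomially many indices. Counting also allows us to list a set in sorted order. We call a computation \emph{elementary} if it nests these operations to constant depth. All our circuits are assembled from such operations by loops over polynomially large index sets, so they are logspace-uniform.

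\subsection{Monge matrices}\label{sec:monge}

A real matrix $A$ is \emph{Monge} if
\begin{equation}\label{eq:monge}
 A(x,y)+A(x',y')\le A(x,y')+A(x',y)\qquad\text{for all }x\le x',\ y\le y'.
\end{equation}
The \emph{min-plus product} of $A$ and $B$ has the entries $\min_z(A(x,z)+B(z,y))$. It is well known that the product of Monge matrices is Monge~\cite{BKR96}. Adding a constant to a row or to a column also preserves \eqref{eq:monge}.

We view matrices $A_1,\dots,A_k$ as a graph with layers $0,\dots,k$. The edge from node $x$ of layer $i-1$ to node $y$ of layer $i$ has cost $A_i(x,y)$. The entries of the product are then the distances from layer $0$ to layer $k$.

\subsection{Networks of monotone maps}

A \emph{network} is a directed graph in which every edge $e$ has a \emph{label} $f_e:[0,w]\to[0,w]$. Labels are nondecreasing, satisfy $f_e(0)=0$, and are given by tables; here $w\le n^{\Oh(1)}$. The label of a walk applies the labels of its edges in order. The empty walk is labelled by the identity. The \emph{closure} $F$ assigns to nodes $s,t$ the pointwise maximum $F_{s,t}$ of the labels of all walks from $s$ to $t$, or the zero map if there is no such walk. Clearly,
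\begin{equation}\label{eq:trans}
 F_{v,t}(F_{s,v}(x))\le F_{s,t}(x).
\end{equation}
A missing edge has the same effect as an edge labelled by the zero map.

A network is \emph{layered} if its nodes are arranged in layers and its edges are all pairs $(u,u')$ with $u'$ in the layer after that of $u$. A \emph{configuration} is a pair $(v,x)$ of a node and a value $x\in[0,w]$. A \emph{run} of length $d$ is a sequence of configurations $(v_0,x_0),\dots,(v_d,x_d)$ in consecutive layers with $x_{i+1}=f_{(v_i,v_{i+1})}(x_i)$. It is \emph{optimal} if $x_j=F_{v_i,v_j}(x_i)$ for all $i\le j$. Subruns of optimal runs are optimal.

\begin{lemma}\label{lem:run}
If $t$ lies in a later layer than $s$, then for every $x$ there is an optimal run from $(s,x)$ to $(t,F_{s,t}(x))$.
\end{lemma}
\begin{proof}
For a node $u'$ in a later layer than $s$, monotonicity gives a predecessor $u$ with $F_{s,u'}(x)=f_{(u,u')}(F_{s,u}(x))$; we take $u=s$ if the layers are consecutive. Going backwards from $t$, we obtain a run with $x_j=F_{s,v_j}(x)$ for all $j$. By \eqref{eq:trans} we have $F_{v_i,v_j}(x_i)\le x_j$. The run itself shows the reverse inequality.
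\end{proof}

\section{Proof of \texorpdfstring{\Cref{thm:monge}}{Theorem 1.2}}

We begin with an overview. Repeated squaring doubles the length of the paths it handles in every round. We will multiply this length by $2^\lambda$ in $\Oh(1)$ rounds on average. The construction has four stages.

\begin{center}
\begin{tabular}{llll}
\toprule
Section & Object & Path length & Rounds\\
\midrule
\ref{sec:refine} & small networks with a known approximation & $2^{\lambda}$ & $\Oh(1)$\\
\ref{sec:small} & small networks & $2^{\Oh(\lambda^2)}$ & $\Oh(\lambda)$\\
\ref{sec:narrow}, \ref{sec:cheap} & narrow networks, Monge matrices with small costs & $2^{\lambda^3}$ & $\Oh(\lambda^2)$\\
\ref{sec:final} & arbitrary Monge matrices & $2^{\lambda^4}$ & $\Oh(\lambda^3)$\\
\bottomrule
\end{tabular}
\end{center}

The saving is made in the first stage. Guessing the value at the middle of a run costs $\log w$ bits, and doing so at each of $\lambda$ levels of recursion would be too expensive. With the help of the approximation we guess only $\Oh(\log K)$ bits at a time. Every such guess either halves the run or narrows the range of its values by a factor $K$.

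Each later stage removes an assumption of the previous one. It fills a two-dimensional array of tables, with the logarithm of the path length as one coordinate and a precision or a scale as the other. Both coordinates take $\Oh(\lambda)$ values. The array can be filled along diagonals, so the number of rounds grows only by a factor $\Oh(\lambda)$.

\subsection{Evaluating shallow circuits}

We first show how to evaluate a recursion whose structure depends on the input.

\begin{lemma}\label{lem:eval}
Suppose that a table describes a circuit with $n^{\Oh(1)}$ gates and depth at most $c\lambda$. Each gate is a constant, or a conjunction or disjunction of a list of at most $K^c$ gates. Then the values of all gates can be computed in one round.
\end{lemma}
\begin{proof}
Pad all lists to length $K^c$ by repeating entries, and let constant gates list themselves. For every gate and every address $\alpha\in[1,K^c]^*$ of length at most $c\lambda$, compute the gate reached by descending along $\alpha$. There are $K^{\Oh(\lambda)}=n^{\Oh(1)}$ addresses. Doubling their length takes one lookup, so this needs depth $\Oh(\log n\log\lambda)$.

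Now the circuit below each gate has been unfolded into a complete $K^c$-ary tree, and the type of each tree node is known. We evaluate these trees bottom-up in depth $\Oh(\lambda\log K)=\Oh(\log n)$.
\end{proof}

\subsection{Refining an approximate closure}\label{sec:refine}

\begin{lemma}\label{lem:refine}
Consider a layered network with layers $0,\dots,2^\lambda$ and at most $K^c$ nodes. Let every edge $e$ have a \emph{fine} label $f_e$ and a \emph{coarse} label $g_e\le f_e$, and let $F$ and $G$ be the two closures. Assume that for all $e$ and $x$,
\begin{equation}\label{eq:few}
 \text{at most $K^c$ values of $f_e$ lie in }[g_e(x)+1,f_e(x)].
\end{equation}
Given the labels and $G$, one can compute $F$ in $\Oh(1)$ rounds.
\end{lemma}

The rest of this subsection proves the lemma. Runs always refer to the fine labels. Note that $G\le F$.

\subsubsection{Tubes}

A \emph{tube} $\tau$ assigns to every node $u$ an interval $W_\tau(u)\subseteq[0,w]$, called its \emph{window}. All windows of the \emph{trivial} tube equal $[0,w]$. Every other tube is a triple $\tau=(v,a,b)$ of a node $v$ and values $a\le b$, and
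\[
 W_\tau(u)=
 \begin{cases}
 [G_{v,u}(a),G_{v,u}(b)] & \text{if $u=v$ or $u$ lies in a later layer than $v$},\\
 \{x: a\le G_{u,v}(x)\le b\} & \text{if $u$ lies in an earlier layer than $v$},\\
 \varnothing & \text{otherwise.}
 \end{cases}
\]
There are $n^{\Oh(1)}$ tubes. The first claim says that an optimal run can enter and leave a tube only at a few places.

\begin{claim}\label{cl:exit}
For every tube $\tau=(v,a,b)$ there is an elementarily computable set $E_\tau$ of $K^{\Oh(1)}$ configurations with the following property. Let $(v_0,x_0),\dots,(v_d,x_d)$ be an optimal run with $v_m=v$ and $x_m\in[a,b]$.
\begin{enumerate}[(i)]
\item If $j>m$ is least with $x_j\notin W_\tau(v_j)$, then $(v_j,x_j)\in E_\tau$.
\item If $i<m$ is greatest with $x_i\notin W_\tau(v_i)$, then $(v_{i+1},x_{i+1})\in E_\tau$.
\end{enumerate}
\end{claim}
\begin{claimproof}
If $u=v$ or $u$ lies in a later layer, put $\theta_u=G_{v,u}(b)$. If $u$ lies in an earlier layer, let $\theta_u$ be the greatest $x$ with $G_{u,v}(x)<a$, if there is one. For every edge $e=(u,u')$ for which $\theta_u$ is defined, let $E_\tau$ contain all $(u',y)$ such that $y$ is a value of $f_e$ in $[g_e(\theta_u)+1,f_e(\theta_u)]$. The size bound follows from \eqref{eq:few}.

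(i) Let $e=(v_{j-1},v_j)$ and $\theta=\theta_{v_{j-1}}$. Optimality gives $x_j=F_{v,v_j}(x_m)\ge G_{v,v_j}(a)$. So $x_j$ lies above its window, and $x_j>G_{v,v_j}(b)\ge g_e(\theta)$. On the other hand $x_{j-1}\le\theta$, so $x_j=f_e(x_{j-1})\le f_e(\theta)$.

(ii) Let $e=(v_i,v_{i+1})$. Optimality gives $G_{v_i,v}(x_i)\le x_m\le b$, and therefore $G_{v_i,v}(x_i)<a$. Hence $\theta=\theta_{v_i}$ is defined, $x_i\le\theta$, and $x_{i+1}\le f_e(\theta)$. Moreover,
\[
 G_{v_{i+1},v}(g_e(\theta))\le G_{v_i,v}(\theta)<a\le G_{v_{i+1},v}(x_{i+1}),
\]
which implies $g_e(\theta)<x_{i+1}$.
\end{claimproof}

The second claim allows us to replace a tube by a thinner one.

\begin{claim}\label{cl:mark}
For every tube $\tau$, every $r\ge1$ and every node $v$, one can elementarily mark $K^{\Oh(1)}$ values in $[0,w]$ such that the following holds. Let $[a,b]$ contain no marked value, and put $\tau'=(v,a,b)$. If $|W_\tau(u)|\le K^r$ and $W_\tau(u)\cap W_{\tau'}(u)\ne\varnothing$, then $|W_{\tau'}(u)|\le K^{r-1}$.
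\end{claim}
\begin{claimproof}
Put $L=K^{r-1}$. Consider every node $u$ with $1\le|W_\tau(u)|\le K^r$, and every multiple $\gamma\in[0,w]$ of $L$ at distance at most $L$ from $W_\tau(u)$. There are at most $K+3$ such $\gamma$ for each $u$. If $u=v$ or $u$ lies in a later layer, mark the least $z$ with $G_{v,u}(z)\ge\gamma$, if there is one. If $u$ lies in an earlier layer, mark $G_{u,v}(\gamma)$.

Let $x\in W_\tau(u)\cap W_{\tau'}(u)$ and $\gamma=L\lfloor x/L\rfloor$. Then $\gamma$ has been considered for $u$, and so has $\gamma+L$ unless it exceeds $w$. If $u=v$ or $u$ is later, each of the two conditions $G_{v,u}(z)\ge\gamma$ and $G_{v,u}(z)\ge\gamma+L$ has a constant truth value on $[a,b]$. If $u$ is earlier, the interval $W_{\tau'}(u)$ contains neither $\gamma$ nor $\gamma+L$. In both cases $W_{\tau'}(u)\subseteq[\gamma,\gamma+L-1]$.
\end{claimproof}

For $r=0$ we mark just the least element of $W_\tau(v)$, if this window is nonempty.

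\subsubsection{The recursion}

Fix $r_0=\Oh(\lambda)$ with $K^{r_0}>w$. A run $(v_0,x_0),\dots,(v_d,x_d)$ is \emph{$(\tau,r)$-confined} if $x_i\in W_\tau(v_i)$ and $|W_\tau(v_i)|\le K^r$ for all $i<d$. Nothing is required of the last configuration. Every subrun of a $(\tau,r)$-confined run is $(\tau,r)$-confined.

We construct a circuit with a gate $X[\tau,r,p,q]$ for every tube $\tau$, every $r\in[0,r_0]$, and all configurations $p,q$ such that $q$ lies $d\ge0$ layers after $p$. If $d\le1$, the gate is a constant, which is true if there is a run from $p$ to $q$.

If $d\ge2$, call the layer $\lfloor d/2\rfloor$ steps after $p$ the \emph{middle} layer. The gate is the disjunction of the following terms. In both kinds of terms, $v$ ranges over the middle layer, and the marks are those for $\tau,r,v$.
\begin{enumerate}[(a)]
\item For every marked value $z$, the term
\[ X[\tau,r,p,(v,z)]\wedge X[\tau,r,(v,z),q]. \]
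\item If $r\ge1$, then for every maximal interval $[a,b]$ of unmarked values, with $\tau'=(v,a,b)$, the terms
\[ X[\tau,r,p,p']\wedge X[\tau',r-1,p',q']\wedge X[\tau,r,q',q]. \]
Here $p'\in E_{\tau'}\cup\{p\}$ lies between the layer of $p$ and the middle layer, inclusively. Likewise, $q'\in E_{\tau'}\cup\{q\}$ lies after the middle layer and not after $q$.
\end{enumerate}

There are $n^{\Oh(1)}$ gates, each has $K^{\Oh(1)}$ terms, and the description of the circuit is elementary. For every gate in a term, either $r$ has decreased and $d$ has not grown, or $r$ is unchanged and $d$ has been replaced by at most $\lceil d/2\rceil$. The depth is therefore $\Oh(r_0+\lambda)=\Oh(\lambda)$, and \Cref{lem:eval} evaluates the circuit.

If $X[\tau,r,p,q]$ is true, then there is a run from $p$ to $q$, because runs can be concatenated. Conversely, we show by induction that $X[\tau,r,p,q]$ is true if there is an optimal $(\tau,r)$-confined run from $p$ to $q$.

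Let $(v_0,x_0),\dots,(v_d,x_d)$ be such a run with $d\ge2$. Put $m=\lfloor d/2\rfloor$ and $v=v_m$. If $x_m$ is marked, a term of kind (a) is true. This case always applies when $r=0$, since then $W_\tau(v)=\{x_m\}$.

Otherwise $r\ge1$, and $x_m$ lies in a maximal unmarked interval $[a,b]$. Put $\tau'=(v,a,b)$. Let $[i,j]\subseteq[0,d-1]$ be the maximal interval of indices that contains $m$ and on which the run stays in the windows of $\tau'$. Put $p'=(v_i,x_i)$ and $q'=(v_{j+1},x_{j+1})$. By \Cref{cl:exit}, $p'\in E_{\tau'}\cup\{p\}$ and $q'\in E_{\tau'}\cup\{q\}$. By \Cref{cl:mark}, the subrun from $p'$ to $q'$ is $(\tau',r-1)$-confined. The other two subruns are $(\tau,r)$-confined, and all three are optimal. Hence a term of kind (b) is true.

Every run is $(\tau_0,r_0)$-confined for the trivial tube $\tau_0$. By \Cref{lem:run}, $F_{s,t}(x)$ is the greatest $y$ for which $X[\tau_0,r_0,(s,x),(t,y)]$ is true, whenever $t$ is later than $s$. This proves \Cref{lem:refine}. \qed

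\subsection{Small networks}\label{sec:small}

The coarse labels will be obtained by rounding. For a layered network and $q\ge0$, let
\[
 f^{(q)}_e(x)=K^q\lfloor f_e(x)/K^q\rfloor,
\]
and let $F^{(q)}$ be the closure for these labels. Then $F^{(0)}=F$ and $F^{(q+1)}\le F^{(q)}$. The numerical difference between $F^{(q+1)}$ and $F^{(q)}$ can be huge, because a label may amplify a rounding error. The following lemma shows that the difference is nevertheless small in the sense of \eqref{eq:few}.

\begin{lemma}\label{lem:few}
In a layered network with $N$ nodes, let $t$ lie in a later layer than $s$. For all $q$ and $x$, at most $KN$ values of $F^{(q)}_{s,t}$ lie in $[F^{(q+1)}_{s,t}(x)+1,F^{(q)}_{s,t}(x)]$.
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_k$ be these values. By monotonicity there are $x_i\le x$ with $F^{(q)}_{s,t}(x_i)=y_i$. For each $i$ choose a run $\rho_i$ from $(s,x_i)$ to $(t,y_i)$ that is optimal for the labels $f^{(q)}_e$.

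Let $v$ be a node after the layer of $s$. The runs that visit $v$ have distinct values at $v$, since by optimality the value at $v$ determines the value at $t$. All these values are multiples of $K^q$. List the runs through $v$ by increasing value. A run that stands $K$ places earlier in the list then has a value that is smaller by at least $K^{q+1}$.

For each layer after that of $s$, up to that of $t$, define a partial map on $[1,k]$. It sends $i$ to the index of the run $K$ places before $\rho_i$, in the list of the node that $\rho_i$ visits in this layer. The map is injective, and it is undefined for at most $K$ indices per node. So the composition of these maps, in the order of the layers, is undefined for at most $KN$ indices. Suppose that $k>KN$, and choose an index on which the composition is defined.

We follow the resulting sequence of indices with the labels $f^{(q+1)}_e$, starting from $(s,x)$. The invariant is that we are at the node of the current run, with a value at least as large as that of the run. We take the next edge of the current run. Compared with the value of this run, the coarser rounding loses less than $K^{q+1}$. Passing to the next index therefore restores the invariant. We arrive at $t$ with a value of at least $\min_i y_i>F^{(q+1)}_{s,t}(x)$, a contradiction.
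\end{proof}

\begin{proposition}\label{prop:small}
Let $c$ be a positive integer. For a network with at most $K^c$ nodes and all nodes $s,t$, the maximum of the labels of all walks from $s$ to $t$ with at most $2^{c\lambda^2}$ edges can be computed in $\Oh(\lambda)$ rounds.
\end{proposition}
\begin{proof}
Take $2^{c\lambda^2}+1$ copies of the node set as layers. Join consecutive layers according to the given network, and allow every node to pass to its own copy by the identity. This layered network has $K^{\Oh(1)}$ nodes, and we need its closure between the first and the last layer. Fix $r_0=\Oh(\lambda)$ with $K^{r_0}>w$.

For $j\in[1,c\lambda]$, cut the network into consecutive \emph{$j$-blocks} of $2^{j\lambda}$ steps. A $j$-block consists of $2^\lambda$ sub-blocks of $2^{(j-1)\lambda}$ steps. For $q\in[0,r_0]$, the table $T(j,q)$ contains $F^{(q)}_{s,t}$ for all nodes $s,t$ on sub-block boundaries of a common $j$-block, including its first and last layer. Let $T(0,q)$ consist of the labels $f^{(q)}_e$. The tables $T(0,q)$ are elementary. So are the tables $T(j,r_0)$, since all labels $f_e^{(r_0)}$ are zero.

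For $j\ge1$ and $q<r_0$, regard each $j$-block as a layered network whose layers are the sub-block boundaries. Its fine labels are the maps $F^{(q)}_{s,t}$ across one sub-block, which are contained in $T(j-1,q)$. Its coarse labels are the corresponding maps $F^{(q+1)}_{s,t}$. These labels and their closure are contained in $T(j,q+1)$. \Cref{lem:few} verifies \eqref{eq:few}. Hence \Cref{lem:refine} yields $T(j,q)$ in $\Oh(1)$ rounds.

We compute all tables with the same value of $j+(r_0-q)$ in parallel. After $\Oh(\lambda)$ rounds we obtain $T(c\lambda,0)$.
\end{proof}

\subsection{Narrow networks}\label{sec:narrow}

We now admit polynomially many nodes, provided that they can be separated by small sets. A \emph{narrow layout} of a network consists of a numbering of its nodes by $1,\dots,N$ and of node sets $S_1,\dots,S_{N-1}$ of size at most $K^c$. We require that every edge between a node $\le\theta$ and a node $>\theta$, in either direction, has an endpoint in $S_\theta$.

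\begin{proposition}\label{prop:narrow}
Consider an acyclic network with $n^{\Oh(1)}$ nodes, in which all paths have at most $K$ edges. Given a narrow layout, its closure $F$ can be computed in $\Oh(\lambda^2)$ rounds.
\end{proposition}
\begin{proof}
Split $[1,N]$ recursively into at most $K$ intervals of almost equal length, until singletons remain. This gives a tree of intervals of height $\Oh(\lambda)$. For a non-singleton interval $J$, let $S(J)$ be the union of the sets $S_\theta$ for the cuts $\theta$ between consecutive children of $J$. Then $|S(J)|\le K^{c+1}$.

For every interval $J$, every $r\in[0,\lambda]$ and all nodes $s,t$, we compute a label $T_{J,r}(s,t)\le F_{s,t}$ with the following property:
\begin{quote}
$T_{J,r}(s,t)$ dominates the label of every path from $s$ to $t$ that has at most $2^{r\lambda^2}$ edges and whose inner nodes lie in $J$.
\end{quote}
For $J=[1,N]$ and $r=\lambda$ this is $F_{s,t}$. If $r=0$ or $|J|=1$, the paths in question have at most two edges, and the computation is elementary.

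Otherwise form a network on the nodes $S(J)\cup\{s,t\}$. The label of $(u,u')$ is the maximum of $T_{J,r-1}(u,u')$ and of all $T_{J',r}(u,u')$, where $J'$ ranges over the children of $J$. Let $T_{J,r}(s,t)$ be the maximum over its walks from $s$ to $t$ with at most $2^{3\lambda^2}$ edges. \Cref{prop:small} computes this in $\Oh(\lambda)$ rounds, and \eqref{eq:trans} shows that $T_{J,r}(s,t)\le F_{s,t}$.

To verify the stated property, cut a path of the above kind into \emph{segments} at its inner nodes from $S(J)$. An edge between two inner nodes of a segment has no endpoint in $S(J)$. So all inner nodes of a segment lie in a single child $J'$, and the segment is dominated by an entry of $T_{J',r}$.

Number the edges of the path from $1$ on. Call a segment \emph{special} if it contains an edge whose number is a multiple of $2^{(r-1)\lambda^2}$. There are at most $2^{\lambda^2}$ special segments. Each maximal stretch of the remaining segments has fewer than $2^{(r-1)\lambda^2}$ edges, so it is dominated by an entry of $T_{J,r-1}$. The path is thus dominated by a walk with at most $2\cdot2^{\lambda^2}+1\le2^{3\lambda^2}$ edges in the new network.

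Process the pairs $(J,r)$ in increasing order of $r$ plus the height of $J$. This takes $\Oh(\lambda)$ stages of $\Oh(\lambda)$ rounds each.
\end{proof}

\subsection{Monge matrices with small costs}\label{sec:cheap}

We return to matrices. In this subsection, layer $0$ consists of a single node, the \emph{source}, and each of the layers $1,\dots,K$ is a copy of $[1,n]$. We know the costs only approximately.

\begin{proposition}\label{prop:cheap}
Let $M_1,\dots,M_K$ be nonnegative real Monge matrices, where $M_1$ has one row, and let $\Delta\le K^c$ be an integer. Assume that every node is reached from the source by a shortest path all of whose edges have cost at most $\Delta$. Given integer matrices $\tilde M_i$ that differ from $M_i$ by at most $1$ in every entry, one can compute the distances from the source to all nodes with additive error at most $3K$ in $\Oh(\lambda^2)$ rounds.
\end{proposition}

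We prove this by constructing a network with a narrow layout.

\subsubsection{Blocks and pivots}

Fix $i$ and write $M=M_i$ and $\tilde M=\tilde M_i$. Call an entry $(x,y)$ \emph{cheap} if $\tilde M(x,y)\le\Delta+1$. Every entry of cost at most $\Delta$ is cheap, so every column has a cheap entry. Every cheap entry has cost at most $\Delta'=\Delta+2$.

\begin{lemma}\label{lem:blocks}
One can elementarily partition the columns into intervals, called \emph{blocks}, and assign to each block $Y$ an interval $X_Y$ of rows and a \emph{pivot} $\pi_Y\in X_Y$, such that:
\begin{enumerate}[(i)]
\item The pivots increase from left to right.
\item If $(x,y)$ is cheap and $y\in Y$, then $x\in X_Y$.
\item $M(\pi_Y,y)\le3\Delta'$ for all $y\in Y$.
\item Every row lies in $\Oh(\log n)$ of the intervals $X_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lo(y)$ be the least row of a cheap entry in a column $\ge y$. Let $\hi(y)$ be the greatest row of a cheap entry in a column $\le y$. Both functions are nondecreasing, and $I(y)=[\lo(y),\hi(y)]$ contains all $x$ for which $(x,y)$ is cheap.

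Call a row \emph{live} if it has a cheap entry. Number the live rows $1,2,\dots$ in increasing order. The \emph{priority} of a live row is the exponent of $2$ in its number. Any nonempty set of consecutive live rows has a unique element of highest priority. Let $\pi(y)$ be this element for the live rows in $I(y)$.

The function $\pi$ is nondecreasing. Indeed, if $y<y'$ and $\pi(y)>\pi(y')$, then both rows lie in $I(y)\cap I(y')$, contradicting uniqueness. Let the blocks be the nonempty fibers of $\pi$. For a block $Y$, let $\pi_Y$ be the value of $\pi$ on $Y$, and put $X_Y=\bigcup_{y\in Y}I(y)$. This is an interval because every $I(y)$ in the union contains $\pi_Y$. So (i) and (ii) hold.

For (iii), write $\pi=\pi(y)$ and choose cheap entries $(x',y)$ and $(\pi,y')$. Suppose that $x'\ge\pi$; the other case is symmetric, with $\hi$ in place of $\lo$. We claim that $M(\pi,y'')\le2\Delta'$ for some $y''\ge y$. If $y'\ge y$, take $y''=y'$. Otherwise choose $y''\ge y$ such that $(\lo(y),y'')$ is cheap. By \eqref{eq:monge} and nonnegativity,
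\[
 M(\pi,y'')\le M(\lo(y),y'')+M(\pi,y')\le2\Delta'.
\]
In the same way, $M(\pi,y)\le M(\pi,y'')+M(x',y)\le3\Delta'$.

The endpoints of each $X_Y$ are live, so it suffices to prove (iv) for a live row $x$. If $x\in X_Y$, then $\pi_Y$ has the highest priority among the live rows between $x$ and $\pi_Y$. Hence $\pi_Y$, and with it $Y$, is determined by its priority and by the side of $x$ on which it lies.
\end{proof}

We apply the lemma to every $M_i$, and we let the source form a block of its own. The layers are now partitioned into blocks. For a block $Y$ of layer $i\ge1$, the set $X_Y$ lies in layer $i-1$.

\subsubsection{From costs to monotone maps}

Each block $Y$ has two orders: the order $+$ from left to right, and the order $-$ from right to left. Let $Y$ lie in layer $i\ge1$, and let $x$ be a node of layer $i-1$. Put $\varepsilon(x,Y)=+$ if $x\le\pi_Y$, and $\varepsilon(x,Y)=-$ otherwise. By \eqref{eq:monge}, the function
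\[
 y\mapsto M_i(x,y)-M_i(\pi_Y,y)
\]
is nondecreasing on $Y$ in the order $\varepsilon(x,Y)$. For $y\in Y$ define
\[
 \beta(y)=\tilde M_i(\pi_Y,y),\qquad
 \psi(x,y)=\max_{y'}\bigl(\tilde M_i(x,y')-\tilde M_i(\pi_Y,y')\bigr).
\]
Here $y'$ ranges over $y$ and the nodes of $Y$ before $y$ in the order $\varepsilon(x,Y)$. For the source put $\beta=0$.

The function $\psi(x,\cdot)$ is nondecreasing in the order $\varepsilon(x,Y)$, and $\psi(x,y)$ differs from $M_i(x,y)-M_i(\pi_Y,y)$ by at most $2$. So the \emph{modified cost} $\psi(x,y)+\beta(y)$ is an integer that differs from $M_i(x,y)$ by at most $3$.

Let $R=K(\Delta+3)+3\Delta'+1$. The nodes of our network are the \emph{states} $(Y,\varepsilon,h)$, where $Y$ is a block, $\varepsilon\in\{+,-\}$ and $h\in[-R,R]$. Values lie in $[0,n]$. The value $t$ at the state $(Y,\varepsilon,h)$ is meant to express the following:
\begin{quote}
$(\ast)$ Each node $y$ among the first $t$ nodes of $Y$ in the order $\varepsilon$ is reached from the source by a path of modified cost at most $h+\beta(y)$.
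\end{quote}
If $t>|Y|$, the first $t$ nodes are all nodes of $Y$.

Let $Y$ and $Y'$ be blocks of consecutive layers. We say that $Y$ \emph{feeds} $Y'$ if $Y\cap X_{Y'}\ne\varnothing$. In this case there is an edge from every state $(Y,\varepsilon,h)$ to every state $(Y',\varepsilon',h')$. Its label maps $t$ to the greatest $t'\in[1,|Y'|]$ for which some $x$ among the first $t$ nodes of $Y$ in the order $\varepsilon$ satisfies
\begin{equation}\label{eq:edge}
 \varepsilon(x,Y')=\varepsilon'\quad\text{and}\quad h+\beta(x)+\psi(x,y')\le h'.
\end{equation}
Here $y'$ is the $t'$-th node of $Y'$ in the order $\varepsilon'$. If there is no such $t'$, the label maps $t$ to $0$. This label is nondecreasing and maps $0$ to $0$. The network is elementary and acyclic, and its paths have at most $K$ edges.

Let $F$ be its closure, and let $s_0$ be the state $(Y_0,+,0)$, where $Y_0$ is the block of the source. For a node $y$ in a block $Y$, let $D(y)$ be the minimum of $h+\beta(y)$ over all states $\sigma=(Y,\varepsilon,h)$ such that $y$ is among the first $F_{s_0,\sigma}(1)$ nodes of $Y$ in the order $\varepsilon$.

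\begin{lemma}\label{lem:correct}
$D(y)$ differs by at most $3K$ from the distance between the source and $y$.
\end{lemma}
\begin{proof}
Statement $(\ast)$ holds for the value $1$ at $s_0$. Every edge preserves $(\ast)$: if \eqref{eq:edge} holds for $y'$, then it holds for all earlier nodes of $Y'$, since $\psi(x,\cdot)$ is nondecreasing. Thus $D(y)$ is at least the modified cost of some path to $y$. This gives the lower bound on $D(y)$.

Conversely, let $y_0,\dots,y_i=y$ be a shortest path whose edges have cost at most $\Delta$. Let $Y_j$ be the block of $y_j$, and let $C_j$ be the modified cost of the first $j$ edges. Put $h_j=C_j-\beta(y_j)$. By \Cref{lem:blocks}(iii), $|h_j|\le R$. Put $\varepsilon_0=+$, and $\varepsilon_j=\varepsilon(y_{j-1},Y_j)$ for $j\ge1$.

By \Cref{lem:blocks}(ii), $Y_{j-1}$ feeds $Y_j$. Moreover, $h_{j-1}+\beta(y_{j-1})+\psi(y_{j-1},y_j)=h_j$. By induction on $j$, the value obtained along the states $(Y_j,\varepsilon_j,h_j)$ is at least the position of $y_j$ in $Y_j$, in the order $\varepsilon_j$. Hence $D(y)\le C_i$, which exceeds the distance by at most $3K$.
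\end{proof}

\subsubsection{A narrow layout}

Define the \emph{parent} of a block $Y$ outside layer $0$ as the block that contains $\pi_Y$. This makes the blocks a tree with root $Y_0$. By \Cref{lem:blocks}(i), the parent map between two layers is nondecreasing. Let $\preceq$ be the preorder of this tree, in which children are visited from left to right. On each layer, $\preceq$ agrees with the order from left to right.

To compute $\preceq$, number the blocks of each layer from $1$ on. The parent maps, extended monotonically to $[0,n]$ with $0\mapsto0$, are the labels of a network that is a path with $K$ edges. This network has only $K+1$ nodes, so it has a trivial narrow layout. \Cref{prop:narrow} therefore gives all ancestors of all blocks in $\Oh(\lambda^2)$ rounds. Now let $Y$ lie in layer $i$ and $Y'$ in a layer $\ge i$. Then $Y\preceq Y'$ if and only if $Y$ equals, or lies to the left of, the ancestor of $Y'$ in layer $i$. Here $Y'$ counts as its own ancestor. The rank of each block is obtained by counting.

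\begin{lemma}\label{lem:layout}
For every block $Z$ one can elementarily find a set $\mathcal S(Z)$ of $\Oh(K\log n)$ blocks with $Z\in\mathcal S(Z)$ and the following property. If $Y$ feeds $Y'$ and exactly one of $Y,Y'$ is $\preceq Z$, then $Y$ or $Y'$ belongs to $\mathcal S(Z)$.
\end{lemma}
\begin{proof}
For every layer $i$ that contains a block $\preceq Z$, let $B_i$ be the last such block. Let $\mathcal S(Z)$ contain $B_i$ and all blocks $Y'$ of layer $i+1$ for which $X_{Y'}$ contains the first or the last node of $B_i$. The size bound follows from \Cref{lem:blocks}(iv).

Let $Y$ lie in layer $i$ and feed $Y'$, and let $P$ be the parent of $Y'$. The interval $X_{Y'}$ meets both $Y$ and $P$.

Suppose first that $Y\preceq Z\prec Y'$. Then $B_i$ exists, and we may assume that $Y$ lies strictly to its left. If $P\succ Z$, then $P$ lies to the right of $B_i$. If $P\preceq Z\prec Y'$, then $Z$ lies in the subtree of $P$, and so $P=B_i$. In both cases $X_{Y'}$ contains the first node of $B_i$.

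Suppose now that $Y'\preceq Z\prec Y$. Then $P\preceq Z$, so $B_i$ exists and $P$ equals $B_i$ or lies to its left. Since $Y$ lies to the right of $B_i$, the interval $X_{Y'}$ contains the last node of $B_i$.
\end{proof}

\begin{proof}[Proof of \Cref{prop:cheap}]
Number the states so that the states of each block are consecutive and the blocks appear in the order $\preceq$. If state number $\theta$ belongs to the block $Z$, let $S_\theta$ consist of all states of the blocks in $\mathcal S(Z)$. Each block has $2(2R+1)=K^{\Oh(1)}$ states. By \Cref{lem:layout}, this is a narrow layout. \Cref{prop:narrow} computes $F$ in $\Oh(\lambda^2)$ rounds. The numbers $D(y)$ are then elementary, and \Cref{lem:correct} bounds their error.
\end{proof}

\subsection{The final construction}\label{sec:final}

It remains to remove the assumption that the relevant costs are small.

\begin{proof}[Proof of \Cref{thm:monge}]
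Append copies of the Monge matrix with entries $2n^{c+1}|x-y|$ until there are exactly $K^\lambda$ matrices. This does not change the product, because any two of its entries differ by at most $2n^{c+1}$. Put $Q=8K$ and multiply all entries by $Q^{\lambda+1}$. It now suffices to approximate the product with additive error $Q^\lambda$ and to round to the nearest multiple of $Q^{\lambda+1}$.

All entries of all partial products are still polynomially bounded. So we can fix $P=\Oh(\lambda)$ with $P>\lambda$ such that $Q^P$ bounds their absolute values.

For $j\in[1,\lambda]$, divide the sequence of matrices into consecutive \emph{$j$-groups} of $K^j$ matrices. Each $j$-group consists of $K$ subgroups of $K^{j-1}$ matrices. Let $A_1,\dots,A_K$ denote the exact products of these subgroups; they are Monge. For $p\in[j,P]$, the table $T(j,p)$ contains, for every $j$-group and every $i\in[1,K]$, an integer matrix that approximates the product of $A_1,\dots,A_i$ with additive error at most $Q^p$. The tables $T(0,p)$ consist of the matrices of the sequence themselves. For $T(j,P)$ we take zero matrices.

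Let $1\le j\le p<P$. We compute $T(j,p)$ from $T(j,p+1)$ and $T(j-1,p-1)$, treating all $j$-groups and all rows $x_0$ in parallel. Regard $x_0$ as the source, and keep only row $x_0$ of $A_1$. Let $d_i(y)$ be the exact distance from $x_0$ to node $y$ of layer $i$ with respect to $A_1,\dots,A_K$. The table $T(j,p+1)$ provides numbers $V_i(y)$ with $|V_i(y)-d_i(y)|\le Q^{p+1}$. Put $V_0(x_0)=d_0(x_0)=0$, and define
\begin{equation}\label{eq:reduced}
 M_i(x,y)=\frac{A_i(x,y)+V_{i-1}(x)-V_i(y)+2Q^{p+1}}{2Q^{p-1}}.
\end{equation}

The matrices $M_i$ are Monge. The number $A_i(x,y)+d_{i-1}(x)-d_i(y)$ is nonnegative, and it is zero on the edges of a shortest path. Hence $M_i$ is nonnegative, and its entries on shortest paths are at most $\Delta=2Q^2$. Summing \eqref{eq:reduced} along a path shows that the shortest paths are unchanged. It also shows that the new distance to node $y$ of layer $i$ is
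\begin{equation}\label{eq:newdist}
 \frac{d_i(y)-V_i(y)+2iQ^{p+1}}{2Q^{p-1}}.
\end{equation}

The table $T(j-1,p-1)$ approximates $A_i$ with error at most $Q^{p-1}$. Substituting this approximation into \eqref{eq:reduced} and rounding gives an integer matrix $\tilde M_i$ that differs from $M_i$ by at most $1$ in every entry. So \Cref{prop:cheap} approximates \eqref{eq:newdist} with error at most $3K$ in $\Oh(\lambda^2)$ rounds. Solving for $d_i(y)$ gives an integer with error at most $6KQ^{p-1}\le Q^p$, as required.

Compute all tables with the same value of $2j+(P-p)$ in parallel. Both tables needed for $T(j,p)$ have a smaller value. After $\Oh(\lambda)$ stages we obtain $T(\lambda,\lambda)$, which determines the product.

Altogether we have used $\Oh(\lambda^3)$ rounds, which gives depth $\Oh(\log^{7/4}n\log\log n)$. Each construction in this section calls the preceding ones polynomially many times, and the calls are nested to constant depth. Hence the size is polynomial.
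\end{proof}

\section{Proof of \texorpdfstring{\Cref{thm:main}}{Theorem 1.1}}\label{sec:words}

A \emph{downward grid} has the vertices $(i,j)\in[0,n]\times[0,n]$. From $(i,j)$ there are edges to $(i,j-1)$, $(i,j+1)$, $(i+1,j)$ and $(i+1,j+1)$, as far as these vertices exist. The edges have nonnegative integer weights bounded by $n^{\Oh(1)}$. A missing edge can be simulated by a weight that exceeds the sum of all genuine weights.

\begin{proposition}\label{prop:grid}
All distances in a downward grid can be computed within the bounds of \Cref{thm:monge}.
\end{proposition}
\begin{proof}
No path ever returns to an earlier row, so distances within a row are sums of consecutive weights. Let $A_i(x,y)$ be the distance from $(i-1,x)$ to $(i,y)$. Such a path contains exactly one edge between the two rows. Minimizing over this edge computes $A_i$ elementarily.

Let $x<x'$ and $y<y'$. By planarity, a path from $(i-1,x)$ to $(i,y')$ and a path from $(i-1,x')$ to $(i,y)$ have a common vertex. Exchanging their remaining parts at this vertex proves \eqref{eq:monge} for $A_i$.

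The distances from row $i$ to row $i'>i$ form the min-plus product of $A_{i+1},\dots,A_{i'}$. We apply \Cref{thm:monge} to all pairs $i<i'$ in parallel.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
Pad both words arbitrarily to length $n$. Omit the edges to the left, and give weight $1$ to the edges to the right and downwards. The diagonal edge into $(i,j)$ has weight $0$ if $u[i]=v[j]$, and weight $1$ otherwise. The distance from $(0,0)$ to $(|u|,|v|)$ is then $\ed(u,v)$~\cite{WF74}. If mismatching diagonals have weight $2$ instead, the distance is $|u|+|v|-2\lcs(u,v)$. Both weight tables are elementary, and \Cref{prop:grid} applies.
\end{proof}

The other problems mentioned in the introduction are treated in the same way. For weighted edit distance, the edges carry the given costs of the edit operations. For dynamic time warping, every edge into $(i,j)$ carries the given distance between the $i$-th point of one sequence and the $j$-th point of the other. For the discrete Fr\'echet distance, we try all entries of the table of point distances as thresholds in parallel; each threshold yields a reachability question. Finally, reachability in a layered grid graph asks whether there is a path of weight $0$ when present edges have weight $0$ and missing edges have weight $1$.

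\begin{thebibliography}{99}

\bibitem{AHVW16}
A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams.
Simulating branching programs with edit distance and friends: or: a polylog shaved is a lower bound made.
In \emph{Proc. STOC}, 2016.

\bibitem{AP88}
A.~Aggarwal and J.~Park.
Notes on searching in multidimensional monotone arrays.
In \emph{Proc. FOCS}, 1988.

\bibitem{ABCDR09}
E.~Allender, D.~A.~M. Barrington, T.~Chakraborty, S.~Datta, and S.~Roy.
Planar and grid graph reachability problems.
\emph{Theory Comput. Syst.}, 45(4):675--723, 2009.

\bibitem{AALM90}
A.~Apostolico, M.~J. Atallah, L.~L. Larmore, and S.~McFaddin.
Efficient parallel algorithms for string editing and related problems.
\emph{SIAM J. Comput.}, 19(5):968--988, 1990.

\bibitem{Bor77}
A.~Borodin.
On relating time and space to size and depth.
\emph{SIAM J. Comput.}, 6(4):733--744, 1977.

\bibitem{BKR96}
R.~E. Burkard, B.~Klinz, and R.~Rudolf.
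Perspectives of Monge properties in optimization.
\emph{Discrete Appl. Math.}, 70(2):95--161, 1996.

\bibitem{CDKMR26}
P.~Chmel, A.~Dudeja, M.~Kouck\'y, I.~Mertz, and N.~Rajgopal.
Frontier space-time algorithms using only full memory.
arXiv:2602.21089, 2026.

\bibitem{Col88}
R.~Cole.
Parallel merge sort.
\emph{SIAM J. Comput.}, 17(4):770--785, 1988.

\bibitem{Gab85}
H.~N. Gabow.
Scaling algorithms for network problems.
\emph{J. Comput. Syst. Sci.}, 31(2):148--168, 1985.

\bibitem{KHO21}
M.~Kiyomi, T.~Horiyama, and Y.~Otachi.
Longest common subsequence in sublinear space.
arXiv:2009.08588, 2020.

\bibitem{Loh26}
M.~Lohrey.
Compressed subsequence checking is PSPACE-complete.
arXiv:2609.14490, 2026.

\bibitem{Sav70}
W.~J. Savitch.
Relationships between nondeterministic and deterministic tape complexities.
\emph{J. Comput. Syst. Sci.}, 4(2):177--192, 1970.

\bibitem{Vol99}
H.~Vollmer.
\emph{Introduction to Circuit Complexity}.
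Springer, 1999.

\bibitem{WF74}
R.~A. Wagner and M.~J. Fischer.
The string-to-string correction problem.
\emph{J. ACM}, 21(1):168--173, 1974.

\end{thebibliography}
\end{document}
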